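\documentclass[letterpaper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage{thmtools,thm-restate}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\match}{\mathcal{M}}
\DeclareMathOperator{\tow}{tow}
\DeclareMathOperator{\err}{err}
\DeclareMathOperator{\TV}{TV}
\renewcommand{\theenumi}{(\roman{enumi})}
\renewcommand{\labelenumi}{\theenumi}

\title{Approximate Maximum Matching in Random Streams\\ Requires Tower-Type Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
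We ask how close to a maximum matching a semi-streaming algorithm can get when the edges of an $n$-vertex graph arrive in a random order. Farhadi, Hajiaghayi and Mahdavi \cite{FHM26} recently obtained a single-pass $(1-\eps)$-approximation for every fixed $\eps>0$. The best lower bound, due to Assadi and Behnezhad \cite{AB21}, forces the space to be roughly exponential in $1/\eps$. We prove that no fixed number of exponentials is enough. We obtain three results, all for unweighted bipartite graphs.
\begin{itemize}
\item For every small $\eps$ and large $n$, a single-pass $(1-\eps)$-approximation needs $n\cdot\tow(\Omega(\log(1/\eps)))$ bits, where $\tow(j)$ is a tower of $j$ twos. No semi-streaming algorithm achieves a ratio of $1-2^{-C\log^* n}$, for an absolute constant $C$. The previous barrier was $1-\Theta(1/\log n)$.
\item A random sample of half of the edges does not determine the size of a maximum matching to within $n\cdot2^{-C\log^* n}$, even with unlimited memory.
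\item If the edges are split at random among $\log n$ players who speak simultaneously, then near-linear communication cannot beat an absolute constant ratio below $1$. Hence there is no approximation scheme by randomized composable coresets of near-linear size.
\end{itemize}
\end{abstract}

\section{Introduction}
Maximum matching has long been the problem on which new algorithmic ideas and new models of computation are tested; see the book of Lov\'asz and Plummer \cite{LP86} for the classical theory. It has played this role in the \emph{semi-streaming} model since that model was defined \cite{FKMSZ05}. Here the edges of a graph with $n$ vertices are read one at a time, and the algorithm may keep only $\tilde O(n)=n\cdot\mathrm{polylog}(n)$ bits.

If an adversary chooses the order of the edges, the ratio $1/2$ of the greedy algorithm is optimal for one pass, as shown by Assadi, Jiang and Xiang \cite{AJX26}. A random order is more helpful. Konrad, Magniez and Mathieu \cite{KMM12} were the first to beat $1/2$ in this setting. After the improvements in \cite{Kon18,GKMS19}, Farhadi, Hajiaghayi, Mai, Rao and Rossi \cite{FHMRR20} reached $3/5$ in bipartite graphs and $6/11$ in general graphs. Their algorithm repeatedly uses a short prefix of the stream to decide which of the later edges to store. Bernstein \cite{Ber20} then reached $2/3-\eps$, and Assadi and Behnezhad \cite{AB21} went slightly above $2/3$. Finally, Farhadi, Hajiaghayi and Mahdavi \cite{FHM26} obtained $1-\eps$ for every fixed $\eps$, even in weighted graphs. On unweighted graphs their algorithm uses $O_\eps(n\log^{C_\eps}n)$ bits. Their theorem leaves the dependence on $\eps$ unspecified.

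This raises the question of whether the model has an approximation scheme with a moderate dependence on $\eps$. Assadi and Behnezhad \cite{AB21} showed that a ratio of $1-\Theta(1/\log n)$ requires $n^{1+\Omega(1/\log\log n)}$ space. This rules out space $\exp((1/\eps)^{0.99})\cdot\tilde O(n)$, but it is consistent with space $2^{O(1/\eps)}\cdot\tilde O(n)$. Table \ref{table:results} lists these results next to ours.

\begin{table}[h]
\centering
\setlength{\tabcolsep}{10pt}
\begin{tabular}{llll}
\toprule
& & \textsc{Approximation Factor} & \textsc{Space}\\
\midrule
Algorithms & Farhadi et al.\ \cite{FHMRR20} & $3/5-o(1)$ & $\tilde O(n)$\\
& Bernstein \cite{Ber20} & $2/3-\eps$ & $\mathrm{poly}(1/\eps)\cdot\tilde O(n)$\\
& Assadi and Behnezhad \cite{AB21} & $2/3+\Omega(1)$ & $\tilde O(n)$\\
& Farhadi et al.\ \cite{FHM26} & $1-\eps$ & $O_\eps(n\log^{C_\eps}n)$\\
\midrule
Lower bounds & Assadi and Behnezhad \cite{AB21} & $1-\Theta(1/\log n)$ & $n^{1+\Omega(1/\log\log n)}$\\
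& \textbf{This paper} & $1-2^{-\Theta(\log^* n)}$ & $n^{1+\Omega(1/\log\log n)}$\\
& \textbf{This paper} & $1-\eps$ & $n\cdot\tow(\Omega(\log\frac1\eps))$\\
\bottomrule
\end{tabular}
\caption{Bounds for bipartite matching in one pass over a random-order stream.}
\label{table:results}
\end{table}

We answer the question in the negative. Let $\tow(0)=1$ and $\tow(j+1)=2^{\tow(j)}$, and let $\log^* x$ be the least $j$ with $\tow(j)\ge x$.

\begin{restatable}{theorem}{mainone}
\label{thm:m1}
There are absolute constants $c,\eps_1,n_1>0$ such that the following holds for all $0<\eps\le\eps_1$ and $n\ge n_1$. Suppose that a randomized single-pass algorithm reads the edges of any $n$-vertex bipartite graph in a uniformly random order, and outputs a $(1-\eps)$-approximate maximum matching with probability at least $2/3$. Then it uses at least
\[
n\cdot\min\Big\{\tow\big(\lfloor c\log(1/\eps)\rfloor\big),\ n^{c/\log\log n}\Big\}
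\]
bits of memory.
\end{restatable}

Taking $\eps=2^{-(\log^* n)/c}$ gives a bound of $n^{1+c/\log\log n}$ bits. So a semi-streaming algorithm can reach every constant ratio below $1$, but it cannot reach $1-1/\log\log\cdots\log n$ for any fixed number of logarithms. Taking $n=\tow(\lfloor c\log(1/\eps)\rfloor)$ shows that in any space bound $f(\eps)\cdot n\log^{C(\eps)}n$ valid for all $n$, the larger of $f(\eps)$ and $C(\eps)$ is at least $\tow(\Omega(\log(1/\eps)))$.

Behind Theorem \ref{thm:m1} is a limit on what a prefix of the stream can reveal, regardless of memory.

\begin{restatable}{theorem}{maintwo}
\label{thm:m2}
There is a constant $C$ such that for every large enough $n$ there are two random $n$-vertex bipartite graphs $G_0,G_1$ and a number $\mu^*$ with the following properties. Each of the inequalities
\[
\mu(G_0)\le\mu^*-n\cdot2^{-C\log^* n},\qquad \mu(G_1)\ge\mu^*+n\cdot2^{-C\log^* n}
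\]
holds with probability at least $1-1/n$, where $\mu$ is the size of a maximum matching. If every edge is kept independently with probability $1/2$, the two resulting random graphs are within total variation distance $1/n$.
\end{restatable}

With a smaller sample, our construction hides a constant fraction of the matching. This gives a constant barrier for protocols in which each player must summarize a random part of the graph alone.

\begin{restatable}{theorem}{mainthree}
\label{thm:m3}
There are absolute constants $c,\eps_0>0$ such that the following holds for all large enough $n$ and all $k\ge\log n$. Suppose that each edge of an $n$-vertex bipartite graph is given to one of $k$ players, independently and uniformly, and that the players simultaneously send one message each to a referee. If the referee outputs a $(1-\eps_0)$-approximate maximum matching with probability at least $2/3$, then the total communication is at least $n^{1+c/\log\log n}$ bits.
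\end{restatable}

A \emph{randomized composable coreset} \cite{AK17} is such a protocol in which each player sends a subgraph. Coresets with $\tilde O(n)$ edges achieve $2/3-\eps$ \cite{ABBMS19}. Theorem \ref{thm:m3} with $k=\lceil\log n\rceil$ shows that they cannot achieve $1-\eps_0$. Thus the approximation scheme of \cite{FHM26} has no analogue for coresets.

\subsection{Related Work}
Goel, Kapralov and Khanna \cite{GKK12} introduced the use of Ruzsa--Szemer\'edi graphs in streaming lower bounds for matching. These are graphs whose edges split into large induced matchings, and the relevant construction is due to Fischer et al.\ \cite{FLNRRS02}. The work closest to ours is \cite{AB21}, which adapts this approach to random order by hiding the important induced matching behind parity gadgets. We keep this outer reduction, and we use a parity gadget as our base case.

Communication under a random partition of the input was studied by Chakrabarti, Cormode and McGregor \cite{CCM08}. Azarmehr and Behnezhad \cite{AzB23} proved a ratio of $5/6-\eps$ for matching in the one-way two-party case. The bound of Theorem \ref{thm:m1} holds in that model as well.

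For estimating the size of a matching, Kapralov, Mitrovi\'c, Norouzi-Fard and Tardos \cite{KMNT20} showed that a constant factor requires $m^{1-o(1)}$ random samples from a graph with $m$ edges. Theorem \ref{thm:m2} concerns samples of size $m/2$. Recursive hard instances for matching also appear in lower bounds on query complexity \cite{BRR24} and on the number of passes \cite{LNNS26}.

\subsection{Overview of Our Construction}
Take a graph made of $t$ induced matchings of linear size, and choose one of them to be special. Attach a gadget to each vertex. The gadget leaves its vertex free if the vertex belongs to the special matching, and uses it up otherwise. Every near-maximum matching then contains most of the special edges. If the first half of the stream does not reveal the states of the gadgets, an algorithm must remember all $t$ matchings.

A gadget has two parameters. Its \emph{gap} is the difference in matching size between its two states, divided by its number of vertices. Its \emph{leak} is the advantage with which a sample of its edges tells the states apart. The gap determines $\eps$, and the leak limits the size of the graph and hence $t$. A parity gadget with leak $2^{-\sigma}$ has gap $\Theta(1/\sigma)$. We obtain the same leak with gap $2^{-O(\log^*\sigma)}$. To do so, we show how to pass from leak $2^{-\mathrm{polylog}\,\sigma}$ to leak $2^{-\sigma}$ while losing only a constant factor in the gap. This takes three steps.

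\begin{itemize}
\item We turn any gadget into a \emph{switch}, which secretly turns a vertex of another graph $H$ on or off. Up to scaling and a known shift, the resulting matching size is close to $\mu(H[S])$, where $S$ is the set of vertices that are on. A sample of the edges reveals the states of only a few switches.

\item We share the secret among the switches. We give two distributions for $S$ that agree on every $D$ vertices, although $\E\mu(H[S])$ differs by a constant fraction of $|V(H)|$. The secret is then safe unless more than $D$ switches leak at once.

\item It remains to find such an $H$ with only $2^{\mathrm{polylog}\,D}$ vertices, which is the main new step. A star with $D^2$ leaves can hide from any $D$ leaves whether some leaf is on, but it spends $D^2$ vertices on one matching edge. We let about $D^2$ stars share each leaf, which makes the gap constant. A lattice with nearly orthogonal directions allows the center of a star to turn itself off whenever another star would interfere. At the same time, the state of each vertex depends on only one secret bit from each of $D^2$ independent families, so the hiding property survives.
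\end{itemize}

The hiding property of one star is a form of the $\Omega(\sqrt t)$ bound on the approximate degree of OR on $t$ bits \cite{NS94}. We prove it with a variant of \v{S}palek's dual polynomial \cite{Spa08}, with a bound on the mean as in the lower bounds for estimating support size \cite{RRSS09,WY19}. The view of such polynomials as secret sharing schemes is from \cite{BIVW16}. Treating a small statistical leak as a rare complete leak is a standard device in cryptography \cite{DDF14}. Our lattice extends the one in \cite{FLNRRS02}.

\section{Preliminaries}
All graphs are simple and bipartite, and logarithms are in base $2$. We write $\mu(G)$ for the size of a maximum matching in $G$, and $G[S]$ for the subgraph induced by $S$. A \emph{random graph} has a fixed labeled vertex set and a fixed bipartition, so only its edges are random. Its \emph{$p$-sample} $G^{(p)}$ is obtained by drawing $G$ and then keeping each edge independently with probability $p$. We write $\TV$ for total variation distance.

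Two random subsets $S_0,S_1$ of a set $V$ are \emph{$D$-wise indistinguishable} if $S_0\cap U$ and $S_1\cap U$ have the same distribution for every $U\subseteq V$ with $|U|\le D$.

We prove our lower bounds in the following model. In a \emph{$(k,p)$-protocol}, where $kp\le1$, the edges are distributed independently. An edge goes to each of $k$ players with probability $p$, and to the referee with the remaining probability $1-kp$. The players simultaneously send messages of prescribed lengths to the referee, who outputs a set of vertex pairs. Shared randomness is allowed. The \emph{cost} is the total length of the messages.

A random-order streaming algorithm with $s$ bits of memory gives a $(1,1/2)$-protocol of cost $s$. The player runs the algorithm on her edges in a random order and sends its state. The referee continues with his edges in a random order. By symmetry, the combined order is uniformly random.

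We use two standard facts about mutual information. If $x_1,\dots,x_d$ are independent uniform bits and $\Pi$ is an $s$-bit function of them, then $\sum_j I(x_j;\Pi)\le s$. By Pinsker's inequality, any guess of $x_j$ from $\Pi$ is correct with probability at most $1/2+\sqrt{I(x_j;\Pi)}$. We also need one concentration bound.

\begin{theorem}[Hoeffding's inequality]
Let $X$ be a sum of $d$ independent random variables, each lying in an interval of length $w$. For every $x\ge0$,
\[
\Pr\big[|X-\E X|\ge x\big]\le2\exp\Big(-\frac{2x^2}{dw^2}\Big).
\]
\end{theorem}

\section{Hiding the Matching Size from a Random Sample}
In this section we construct our gadgets and prove Theorem \ref{thm:m2}. Fix a sampling rate $0<p\le1/2$.

\begin{definition}
A \emph{$(w,\gamma,q)$-pair}, where $\gamma>0$, consists of two random graphs $F_0,F_1$ on the same $w$ vertices with the same bipartition. All outcomes of both graphs have the same number of edges, and
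\[
\E\mu(F_1)-\E\mu(F_0)\ge\gamma w,\qquad \TV\big(F_0^{(p)},F_1^{(p)}\big)\le q.
\]
\end{definition}

We start from a version of the parity gadget of \cite{AB21}.

\begin{lemma}
\label{lem:parity}
For every integer $j\ge1$ there is a $\big(12j+6,\ \frac1{12j+6},\ p^j\big)$-pair.
\end{lemma}
\begin{proof}
Let $h=3j$. For $0\le i\le h$ and $z\in\{0,1\}$, take an edge $u_{i,z}v_{i,z}$. Attach a new leaf to $u_{0,0}$ and another to $v_{h,1}$. To draw $F_b$, choose bits $x_1,\dots,x_h$ uniformly subject to having parity $b$. For each $1\le i\le h$, add the two edges $v_{i-1,z}\,u_{i,z\oplus x_i}$ with $z\in\{0,1\}$, and call them stage $i$.

The graph has $4h+6$ vertices and consists of two paths. If $b=1$, both new leaves are on the same path, and $\mu=2h+3$. If $b=0$, each path has $2h+3$ vertices, and $\mu=2h+2$.

Index each edge of a stage by its endpoint $v_{i-1,z}$, and condition on the set of sampled indices. If some stage is missed entirely, the remaining bits are uniform for both values of $b$. So the total variation distance is at most $(2p-p^2)^{3j}$. This is at most $p^j$, because $p^2(2-p)^3\le1$ for $p\le1/2$.
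\end{proof}

\subsection{Hiding a matching from a few vertices}
We first build a set with $t$ labelings by $a$-bit strings. One label of a point can be changed at will, and the other labels are protected as long as the point lands in the interior of their regions.

\begin{lemma}
\label{lem:lattice}
Let $a\ge1$ and $t\ge2$ be integers, and let $\ell=256a^4\lceil\log(at)\rceil$. There is an abelian group $\Gamma$ of order $(2\ell)^{\ell+a}$ with the following structure. For each $i\in[t]$ there are a map $c_i:\Gamma\to\{0,1\}^a$, sets $O_i,I_i\subseteq\Gamma$, and elements $\tau_{i,z}\in\Gamma$ for $z\in\{0,1\}^a$, with $\tau_{i,0}=0$, such that:
\begin{enumerate}
\item\label{it:size} The sets $O_i$ have a common size, which is between $2^{-a-1}|\Gamma|$ and $2^{-a}|\Gamma|$.
\item\label{it:move} If $x\in O_i$ and $y=x+\tau_{i,z}$, then $y\in I_i$ and $c_i(y)=z$.
\item\label{it:stay} If $x\in\Gamma$, and $y=x+\tau_{i,z}$ lies in $I_{i'}$ for some $i'\ne i$, then $c_{i'}(x)=c_{i'}(y)$.
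\end{enumerate}
\end{lemma}
\begin{proof}
Let $u=\lceil\log(at)\rceil$, $\theta=32a^2u$ and $\rho=a\theta$, so that $\ell=8a\rho$. Choose independent uniform vectors $v_{i,j}\in\{-1,1\}^\ell$ for $i\in[t]$ and $j\in[a]$. By Hoeffding's inequality, the inner product of two of them exceeds $\theta$ in absolute value with probability at most $2\exp(-\theta^2/(2\ell))=2e^{-2u}$. There are fewer than $4^u/2$ pairs. So we can fix the vectors such that all inner products between different ones lie in $[-\theta,\theta]$.

Let $\Gamma=\Z_{2\ell}^{\ell}\times\Z_{2\ell}^{a}$. For $x=(x',x'')\in\Gamma$ and $z\in\{0,1\}^a$, define
\[
\phi_{i,j}(x)=\langle v_{i,j},x'\rangle+x''_j\in\Z_{2\ell},
\qquad
\tau_{i,z}=\Big(\sum_{j=1}^a z_jv_{i,j},\ 0\Big).
\]
For all $x,i,i',j,z$, the choice of the vectors gives an integer $\delta$ with $|\delta|\le a\theta=\rho$ such that
\begin{align}
\label{eq:shift}
\phi_{i',j}(x+\tau_{i,z})=\phi_{i',j}(x)+\delta+
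\begin{cases}\ell z_j&\text{if }i'=i,\\0&\text{if }i'\ne i.\end{cases}
\end{align}

Split $\Z_{2\ell}$ into half $0$, which is $\{0,\dots,\ell-1\}$, and half $1$, which is the rest. Call a residue \emph{$h$-deep} if adding any integer in $[-h,h]$ leaves it in the same half. Let the $j$-th bit of $c_i(x)$ be the half that contains $\phi_{i,j}(x)$. Let $I_i$ be the set of $x$ for which $\phi_{i,1}(x),\dots,\phi_{i,a}(x)$ are all $\rho$-deep. Let $O_i$ be the set of $x$ for which they are all $2\rho$-deep and lie in half $0$.

Adding $\ell$ exchanges the halves and preserves depth, so \ref{it:move} and \ref{it:stay} follow from (\ref{eq:shift}). For \ref{it:size}, fix $i$ and choose $x$ uniformly. Because of the coordinates $x''$, the values $\phi_{i,1}(x),\dots,\phi_{i,a}(x)$ are independent and uniform. Therefore
\[
\frac{|O_i|}{|\Gamma|}=\Big(\frac{\ell-4\rho}{2\ell}\Big)^a=2^{-a}\Big(1-\frac1{2a}\Big)^a\in\big[2^{-a-1},2^{-a}\big].\qedhere
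\]
\end{proof}

The next claim is the hiding property of a single star. We prove it in Appendix \ref{sec:appx}.

\begin{restatable}{claim}{starclaim}
\label{claim:star}
Let $D\ge2$ be an integer. A set of $t=D^2$ elements has $D$-wise indistinguishable random subsets $K^0,K^1$ such that
\[
\Pr[K^1\ne\emptyset]-\Pr[K^0\ne\emptyset]=\frac1{96}.
\]
Moreover, there is a number $\pi\le1/t$ such that every element lies in $K^b$ with probability $\pi$, for both $b=0$ and $b=1$.
\end{restatable}

We now pack many stars into one graph.

\begin{lemma}
\label{lem:host}
For every large enough even integer $a$, there are a bipartite graph $H$ with $N\le2^{a^6}$ vertices and $2^{a/2}$-wise indistinguishable random sets $S_0,S_1\subseteq V(H)$ such that
\[
\E\mu(H[S_1])-\E\mu(H[S_0])\ge\frac N{1000}.
\]
\end{lemma}
\begin{proof}
Let $D=2^{a/2}$ and $t=2^a$, and apply Lemma \ref{lem:lattice}. The two sides of $H$ are
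\[
A=\Gamma,\qquad B=\{(x,i): i\in[t],\ x\in O_i\}.
\]
Join $(x,i)\in B$ to $x+\tau_{i,z}\in A$ for every $z\in\{0,1\}^a$. By \ref{it:size} we have $|\Gamma|/2\le|B|\le|\Gamma|$. Hence $|B|\ge N/3$. Also $\log N=O(a^5\log a)$, which is at most $a^6$ for large $a$.

To draw $S=S_b$, take independent copies $K_1,\dots,K_t\subseteq\{0,1\}^a$ of the set $K^b$ from Claim \ref{claim:star}. Call $i$ a \emph{witness} for $y\in A$ if $y\in I_i$ and $c_i(y)\in K_i$. The set $S$ is given by two rules.
\begin{itemize}
\item A vertex $y\in A$ is in $S$ if it has a witness.
\item A vertex $(x,i)\in B$ is in $S$ if $c_{i'}(x)\notin K_{i'}$ for every $i'\ne i$.
\end{itemize}

To decide whether one vertex is in $S$, we test at most one fixed string for membership in each $K_i$. So for $|U|\le D$, the set $S\cap U$ is a fixed function of $(K_i\cap Q_i)_{i\in[t]}$, where the $Q_i$ are fixed sets of size at most $D$. These $t$ intersections are independent, and each has a distribution that does not depend on $b$. Thus $S_0$ and $S_1$ are $D$-wise indistinguishable.

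Next we determine $H[S]$. Let $(x,i)\in S$, and consider its neighbor $y=x+\tau_{i,z}$. If some $i'\ne i$ were a witness for $y$, then \ref{it:stay} would give $c_{i'}(x)=c_{i'}(y)\in K_{i'}$, contradicting $(x,i)\in S$. By \ref{it:move}, the index $i$ is a witness for $y$ exactly when $z\in K_i$. This has two consequences.

First, a vertex $(x,i)\in S$ has a neighbor in $S$ if and only if $K_i\ne\emptyset$. Second, a vertex $y\in A\cap S$ has at most one neighbor $(x,i)$ in $S$. Indeed, $i$ must be the only witness for $y$, and then $x=y-\tau_{i,c_i(y)}$. So the edges of $H[S]$ form disjoint stars with centers in $B$, and
\[
\mu(H[S])=\big|\{(x,i)\in B\cap S: K_i\ne\emptyset\}\big|.
\]
The event $(x,i)\in S$ is independent of $K_i$, and it has probability $(1-\pi)^{t-1}$ for both values of $b$. Therefore
\begin{align*}
\E\mu(H[S_1])-\E\mu(H[S_0])
&=|B|\,(1-\pi)^{t-1}\cdot\frac1{96}&&\text{By Claim \ref{claim:star}.}\\
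&\ge\frac N3\cdot\frac1e\cdot\frac1{96}&&\text{Since $\pi\le1/t$.}
\end{align*}
The last expression exceeds $N/1000$.
\end{proof}

\subsection{Building switches}
We now use a pair to turn vertices on and off in secret. From here on, let $\eta=2^{-12}$.

\begin{construction}[Switch]
\label{con:switch}
Let $(F_0,F_1)$ be a $(w,\gamma,q)$-pair. Put
\[
r=\lceil(\eta\gamma)^{-2}\rceil,\qquad m_0=\lfloor r\,\E\mu(F_0)\rfloor,\qquad m_1=\lceil r\,\E\mu(F_1)\rceil,\qquad W=m_1-m_0.
\]
A \emph{switch in state $b$} is the following random graph. Its \emph{core} $C$ is a disjoint union of $r$ independent copies of $F_b$. Let $X$ be the left side of the core. Add $|X|-m_1$ \emph{dummies} and $W$ \emph{terminals}, and join each of them to all of $X$. The \emph{error} of the switch is $|\mu(C)-m_b|$.
\end{construction}

We have $m_1\le|X|$ and $W\ge\gamma rw$. The number of vertices of a switch is
\begin{align}
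\label{eq:size}
rw+|X|-m_0\ \le\ 2rw\ \le\ 2W/\gamma.
\end{align}
Each copy of $F_b$ has matching size in $[0,w/2]$, so $\mu(C)$ has variance at most $rw^2/16$. Since $w\ge2$, the expected error is at most
\begin{align}
\label{eq:error}
w\sqrt r/4+1\ \le\ w\sqrt r\ \le\ \eta\gamma rw\ \le\ \eta W.
\end{align}

Let $V$ be a set that is split into two sides, and let $S\subseteq V$. Let $J$ be a graph on $V\times[W]$ in which every edge goes between the two sides. We define $G(J,S)$ by adding to $J$ an independent switch for each $v\in V$. This switch has terminals $\{v\}\times[W]$, and it is in state $1$ if $v\in S$ and in state $0$ otherwise. The result is bipartite: put the set $X$ of this switch on the side opposite to $v$, and its other vertices on the side of $v$. Let $J_S$ be the subgraph of $J$ induced by $S\times[W]$, and let $\err$ be the sum of the errors of all the switches.

\begin{lemma}
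\label{lem:switch}
For every outcome of $G=G(J,S)$ and every matching $\match$ in $G$,
\[
\mu(G)\ge|V||X|+\mu(J_S)-\err,
\qquad
|\match|\le|V||X|+|\match\cap E(J_S)|+\err.
\]
\end{lemma}
\begin{proof}
For the first inequality, take a maximum matching of $J_S$ and of every core. In each switch, match as many of the remaining vertices of $X$ as possible to dummies. In state $0$, use the terminals as well. A switch in state $b$ has $|X|-m_b$ such partners available. So it contributes $\min\{|X|,\ \mu(C)+|X|-m_b\}$ edges, which is at least $|X|$ minus its error.

For the second inequality, consider a switch in state $0$. Every edge that touches it either lies in its core or touches a dummy or a terminal. So $\match$ has at most $\mu(C)+|X|-m_0$ such edges. In a switch in state $1$, every edge of the switch touches $X$, so $\match$ has at most $|X|$ of them. All other edges of $\match$ lie in $J_S$.
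\end{proof}

The next lemma says that a sample of the edges reveals no more than the states of a few random switches.

\begin{lemma}
\label{lem:expose}
Suppose that $rq<1$, and let $S$ be random. The $p$-samples of all the switches in $G(J,S)$ can be generated, jointly with $S$, as follows. Independently of $S$, choose a set $U\subseteq V$ that contains each element independently with probability $rq$. Then apply a fixed randomized procedure to $(U,S\cap U)$.
\end{lemma}
\begin{proof}
Let $P_b$ be the distribution of the $p$-sample of a switch in state $b$. The edges outside the core are the same in both states, so $\TV(P_0,P_1)\le rq$. The pointwise minimum of $P_0$ and $P_1$ therefore has mass at least $1-rq$. Normalize it to a distribution $Q$. Then $P_b=(1-rq)Q+rq\,Q_b$ for some distributions $Q_0,Q_1$. Independently for each $v$, the procedure draws from $Q$ if $v\notin U$, from $Q_1$ if $v\in S\cap U$, and from $Q_0$ otherwise.
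\end{proof}

\subsection{Reducing the leak}
Attaching switches to the graph of Lemma \ref{lem:host} gives our recursive step.

\begin{lemma}
\label{lem:amplify}
Let $a$ be as in Lemma \ref{lem:host}. Suppose that there is a $(w,\gamma,q)$-pair with $2^{a^6}rq\le1/2$, where $r=\lceil(\eta\gamma)^{-2}\rceil$. Then there is a $(w',\eta\gamma,2^{-D})$-pair with $D=2^{a/2}$ and $w'\le2^{a^6}\cdot2rw$.
\end{lemma}
\begin{proof}
Take $H,N,S_0,S_1$ from Lemma \ref{lem:host}. Let $J$ consist of $W$ disjoint copies of $H$, one on each set $V(H)\times\{j\}$. The new pair is $F'_b=G(J,S_b)$. Its vertex set, bipartition and number of edges are fixed. By (\ref{eq:size}), it has $w'\le2Nrw\le2NW/\gamma$ vertices.

Lemma \ref{lem:switch} shows that $\mu(F'_b)$ is within $\err$ of $N|X|+W\mu(H[S_b])$. Hence
\begin{align*}
\E\mu(F'_1)-\E\mu(F'_0)
&\ge NW/1000-2\eta NW&&\text{By Lemma \ref{lem:host} and (\ref{eq:error}).}\\
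&\ge2\eta NW&&\text{Since $4\eta<1/1000$.}\\
&\ge\eta\gamma w'.
\end{align*}

The sample of $J$ is independent of the switches and of $b$. Generate the samples of the switches as in Lemma \ref{lem:expose}. Conditioned on any $U$ with $|U|\le D$, they have the same distribution for both values of $b$, because $S_0\cap U$ and $S_1\cap U$ do. So the total variation distance is at most
\[
\Pr\big[|U|>D\big]\le(Nrq)^{D+1}\le2^{-D}.\qedhere
\]
\end{proof}

To iterate this step, define $g(\sigma)=2\,(2\lceil\log\sigma\rceil)^6$. Fix an absolute integer constant $\sigma_0$ such that for all $\sigma\ge\sigma_0$, Lemma \ref{lem:host} applies to $a=2\lceil\log\sigma\rceil$, and
\begin{align}
\label{eq:g}
g(\sigma)\le\sigma/16,\qquad g(g(\sigma))\le\log\sigma.
\end{align}
Let $L_p(\sigma)$ be the number of applications of $g$ needed to bring $\sigma$ down to at most $\sigma_0\log(1/p)$. By (\ref{eq:g}), every two applications reduce $\log^*$ by at least one, so $L_p(\sigma)\le2\log^*\sigma$. Put $w_0=12\sigma_0+6$ and
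\begin{align}
\label{eq:gamma}
\gamma_p(\sigma)=\frac{\eta^{L_p(\sigma)}}{w_0}\ \ge\ \frac{2^{-24\log^*\sigma}}{w_0}.
\end{align}

\begin{theorem}
\label{thm:pair}
For every $0<p\le1/2$ and $\sigma\ge1$, there is a $(w,\gamma_p(\sigma),2^{-\sigma})$-pair with $w\le w_02^{\sigma/8}$.
\end{theorem}
\begin{proof}
We use induction on $L=L_p(\sigma)$. If $L=0$, then $p^{\sigma_0}\le2^{-\sigma}$, and Lemma \ref{lem:parity} with $j=\sigma_0$ gives the pair.

Suppose that $L\ge1$, so that $\sigma>\sigma_0$. Let $a=2\lceil\log\sigma\rceil$, and take the pair that the induction hypothesis gives for $g(\sigma)=2a^6$. For this pair we have $r=w_0^2\,2^{24L}$. By (\ref{eq:g}) we have $L\le a/2$. Also $\log w_0\le\log(18\sigma)\le5+a/2$. Therefore $\log(2r)\le11+13a\le a^6$, which gives
\[
2^{a^6}\cdot2r\le2^{g(\sigma)}.
\]
So Lemma \ref{lem:amplify} applies. The new pair has gap parameter $\eta^L/w_0$, and its leak is at most $2^{-\sigma}$ because $2^{a/2}\ge\sigma$. It has at most $2^{g(\sigma)}\cdot w_02^{g(\sigma)/8}\le w_02^{\sigma/8}$ vertices.
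\end{proof}

\maintwo*
\begin{proof}
Apply Theorem \ref{thm:pair} with $p=1/2$ and $\sigma=2\log n$. We get a $(w,\gamma,n^{-2})$-pair with $w\le w_0n^{1/4}$ and $\gamma\ge2^{-O(\log^* n)}$. Let $G_b$ consist of $\lfloor n/w\rfloor$ independent copies of $F_b$, padded with isolated vertices. The samples of $G_0$ and $G_1$ are within distance $1/n$.

The expected matching sizes differ by at least $\gamma n/2$. Let $\mu^*$ be their midpoint. By Hoeffding's inequality, $\mu(G_b)$ deviates from its mean by $\gamma n/8$ or more with probability at most $2\exp(-\gamma^2n/(32w))\le1/n$. Otherwise it lies on the correct side of $\mu^*$, at distance at least $\gamma n/8$.
\end{proof}

\section{Reduction from Hidden Matching Size to Space Lower Bounds}
In this section we use switches to hide which edges an algorithm has to remember. The case $a=1$ of Lemma \ref{lem:lattice} recovers the Ruzsa--Szemer\'edi graphs of \cite{FLNRRS02}, up to constants.

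\begin{lemma}
\label{lem:rs}
Let $t\ge2$ and $\ell=256\lceil\log t\rceil$. There is a bipartite graph $R=(A,B,E)$ with $|A|=|B|=(2\ell)^{\ell+1}$ whose edges are partitioned into induced matchings $M_1,\dots,M_t$ of a common size $\nu\ge|A|/4$.
\end{lemma}
\begin{proof}
Apply Lemma \ref{lem:lattice} with $a=1$. Let $A$ and $B$ be copies of $\Gamma$, and let $M_i=\{(x,x+\tau_{i,1}):x\in O_i\}$. By \ref{it:move}, every left endpoint $x$ of $M_i$ has $c_i(x)=0$, and every right endpoint $y$ has $y\in I_i$ and $c_i(y)=1$. By \ref{it:stay}, no edge of another matching joins such an $x$ to such a $y$. So the matchings are disjoint and induced. Their size is given by \ref{it:size}.
\end{proof}

Both remaining theorems follow from one communication bound.

\begin{theorem}
\label{thm:comm}
There is an absolute constant $\sigma_1$ with the following property. Let $p\le1/2$, $1/2\le kp\le1$ and $\sigma_1\le\sigma\le\log n$, and put $\gamma=\gamma_p(\sigma)$. Suppose that on every $n$-vertex bipartite graph $G$, a $(k,p)$-protocol outputs a matching of $G$ of size at least $\mu(G)-2^{-13}\gamma n$ with probability at least $2/3$. Then its cost is at least $n\cdot2^{\sigma/(2000\log\sigma)}$.
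\end{theorem}
\begin{proof}
We define a hard distribution, and then bound from both sides how well the referee can guess certain bits of the input.

\medskip\noindent\textbf{The hard distribution.}
Let $t=2^{\lfloor\sigma/(1024\log\sigma)\rfloor}$, and take $R$ from Lemma \ref{lem:rs}. Let $V=A\cup(B\times\{0,1\})$ and $N=|V|=3|A|$. Build switches from the pair of Theorem \ref{thm:pair}, so that $q=2^{-\sigma}$ and $r=2^{O(\log^*\sigma)}$. We have $\ell\le\sigma/(4\log\sigma)$. So if $\sigma_1$ is large enough, then $N\le2^{\sigma/2}$, and
\begin{align}
\label{eq:params}
Nrq\le2^{-9},\qquad 2Nrw\le2^\sigma\le n.
\end{align}

A \emph{block} is the graph $G(J,S)$ for the following independent choices of $S$ and $J$.
\begin{itemize}
\item Choose an index $i^*\in[t]$ uniformly. The set $S$ consists of the left endpoints of $M_{i^*}$ and both copies of its right endpoints.
\item A \emph{slot} is a pair $e=((u,v),j)$ with $(u,v)\in E(R)$ and $j\in[W]$. Each slot has an independent uniform bit $x_e$. It contributes to $J$ one edge, which joins $(u,j)$ to $((v,x_e),j)$.
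\end{itemize}
A slot is \emph{special} if $(u,v)\in M_{i^*}$. Since $M_{i^*}$ is induced, $J_S$ is a matching that consists of the edges of the $\nu W$ special slots.

By (\ref{eq:size}) and (\ref{eq:params}), a block has at most $n$ vertices. Let $G$ consist of as many independent blocks as fit into $n$ vertices, say $d$, padded with isolated vertices. The number of edges of $G$ is fixed, so it may be known to everyone. Let $Z=d\nu W$ be the total number of special slots. The blocks cover at least $n/2$ vertices, so (\ref{eq:size}) gives $2dNW/\gamma\ge n/2$. Since $\nu\ge N/12$,
\begin{align}
\label{eq:Z}
Z\ge dNW/12\ge\gamma n/48.
\end{align}
By averaging, we may fix the random bits of the protocol so that it succeeds with probability at least $2/3$ over $G$ and the partition of its edges. Let $s$ be its cost.

\medskip\noindent\textbf{A successful protocol reveals many special bits.}
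We guess each $x_e$ from the output. If the output contains exactly one of the two possible edges of slot $e$, we guess the corresponding bit, and otherwise we guess $0$. Let $Z'$ be the number of special slots whose edge goes to a player, and let $Z''$ be the number of these that we guess correctly.

Suppose that the protocol succeeds. By Lemma \ref{lem:switch}, applied to all blocks together, its output misses at most $2\err+2^{-13}\gamma n$ special edges. Every special edge in the output gives a correct guess. So in this case $Z''\ge Z'-2\err-2^{-13}\gamma n$.

The variable $Z'$ is binomial with parameters $Z$ and $kp$. Hence $\E|Z'-kpZ|\le\sqrt Z/2\le0.006Z$, as $Z\ge|A|/4>10^4$. By (\ref{eq:error}) and (\ref{eq:Z}), we have $2\,\E[\err]\le24\eta Z\le0.006Z$ and $2^{-13}\gamma n\le0.006Z$. Therefore
\begin{align}
\label{eq:lower}
\E Z''\ \ge\ \frac23\,kpZ-0.018Z\ \ge\ \frac12\,kpZ+\frac Z{16},
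\end{align}
where the last step uses $kp\ge1/2$.

\medskip\noindent\textbf{Short messages reveal few special bits.}
Let $\omega$ record who receives the edge of each slot. Let $Y$ record the indices $i^*$ of all blocks, all edges of the switches, and who receives those edges. Then $\omega$, $Y$ and the vector of bits $x$ are independent. Let $Y_h$ be the set of switch edges that player $h$ receives. Her message $\Pi_h$ is a function of $Y_h$, $\omega$ and the bits of her own slots.

Fix values of $Y_h$ and $\omega$. If slot $e$ belongs to player $h$, let $f_h(e)$ be the mutual information between $x_e$ and $\Pi_h$ given these values. Otherwise let $f_h(e)=0$. Thus $f_h(e)\in[0,1]$ is a function of $(Y_h,\omega)$. Writing $f(e)=\sum_hf_h(e)$, we always have
\begin{align}
\label{eq:budget}
\sum_ef(e)\le s.
\end{align}

Given $(Y,\omega)$, the other messages and the referee's edges are independent of the bits of player $h$. So our guess for one of her slots $e$ is correct with probability at most $1/2+\sqrt{f(e)}$. By the Cauchy--Schwarz inequality,
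\begin{align}
\label{eq:upper}
\E Z''\le\frac12\,kpZ+\Big(Z\cdot\E\sum_{e\text{ special}}f(e)\Big)^{1/2}.
\end{align}

To bound the last sum, fix a player $h$ and a block $\beta$. The set $Y_h$ is a $p$-sample of the switches, so we may generate it as in Lemma \ref{lem:expose}, independently of $\omega$. There are two cases for the set $U$ of that lemma.
\begin{itemize}
\item \textbf{Case 1}: $U$ contains no switch of block $\beta$. Conditioned on this event, the index of $\beta$ is uniform and independent of $(Y_h,\omega)$. So each slot of $\beta$ is special with probability $1/t$, independently of $f_h$.
\item \textbf{Case 2}: $U$ contains a switch of block $\beta$. This has probability at most $Nrq$. Conditioned on it, player $h$ holds $p\nu W$ special slots of $\beta$ in expectation, and each has $f_h(e)\le1$.
\end{itemize}
Together the cases give
\[
\E\sum_{e\in\beta\text{ special}}f_h(e)\le\frac1t\,\E\sum_{e\in\beta}f_h(e)+Nrq\cdot p\nu W.
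\]
We sum over all players and blocks, and obtain
\begin{align*}
\frac Z{256}&\le\E\sum_{e\text{ special}}f(e)&&\text{By (\ref{eq:lower}) and (\ref{eq:upper}).}\\
&\le\frac st+Nrq\cdot kpZ&&\text{By (\ref{eq:budget}).}\\
&\le\frac st+\frac Z{512}.&&\text{By (\ref{eq:params}).}
\end{align*}
Hence $s\ge tZ/512\ge2^{-15}\gamma tn$ by (\ref{eq:Z}). By (\ref{eq:gamma}) and the choice of $t$, this is at least $n\cdot2^{\sigma/(2000\log\sigma)}$ if $\sigma_1$ is large enough.
\end{proof}

It remains to choose the parameters. In both proofs below, $c=1/2000$. Note that a $(1-\eps)$-approximate matching has size at least $\mu(G)-\eps n$.

\mainone*
\begin{proof}
The algorithm gives a $(1,1/2)$-protocol whose cost is its memory. Let $j=\lfloor c\log(1/\eps)\rfloor$ and $\sigma=\min\{\tow(j),\log n\}$. If $\eps_1$ is small enough and $n_1$ is large enough, then $\sigma\ge\sigma_1$ and $2^{c\sigma/\log\sigma}\ge\sigma$. Since $\log^*\sigma\le j$, inequality (\ref{eq:gamma}) gives
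\[
2^{-13}\gamma_{1/2}(\sigma)\ \ge\ \frac{2^{-13-24j}}{w_0}\ \ge\ \frac{2^{-13}\sqrt\eps}{w_0}\ \ge\ \eps,
\]
again for small enough $\eps_1$. So Theorem \ref{thm:comm} applies, and the memory is at least $n\cdot2^{c\sigma/\log\sigma}$. This is at least $n\cdot\tow(j)$ if $\sigma=\tow(j)$, and it equals $n^{1+c/\log\log n}$ if $\sigma=\log n$.
\end{proof}

\mainthree*
\begin{proof}
The protocol is a $(k,p)$-protocol with $p=1/k$. Let $\sigma=\log n$. By (\ref{eq:g}),
\[
g(g(\sigma))\le\log\log n\le\sigma_0\log(1/p).
\]
So $L_p(\sigma)\le2$, and $\gamma_p(\sigma)\ge2^{-24}/w_0$. Theorem \ref{thm:comm} now gives the result with $\eps_0=2^{-37}/w_0$.
\end{proof}

We have not optimized any constants. We also do not know whether the height $\log(1/\eps)$ in Theorem \ref{thm:m1} is optimal. It comes from the constant factor lost in each use of Lemma \ref{lem:amplify}.

\appendix
\section{Omitted proofs}
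\label{sec:appx}

\starclaim*
\begin{proof}
We first construct the sizes of the two sets. For $-D\le j\le D$, let $\beta_j=(-1)^j\binom{2D}{D+j}/\binom{2D}{D}$. Then $\beta_0=1$ and $|\beta_j|\le1$. A finite difference of order $2D$ vanishes on polynomials of smaller degree, so $\sum_j\beta_jP(j^2)=0$ for every polynomial $P$ of degree less than $D$.

Define $\psi:\{0,\dots,t\}\to\mathbb R$ by requiring that, for every function $Q$,
\begin{align}
\label{eq:psi}
\sum_{y=0}^t\psi(y)Q(y)=\sum_{j=-D}^D\beta_j\bigg(\frac{Q(j^2)}{(j^2-2)(j^2-3)}+\frac{Q(2)}{j^2-2}-\frac{Q(3)}{j^2-3}\bigg).
\end{align}
In particular $\psi(0)=1/6$. Let $Q$ be a polynomial of degree at most $D$. The expression in parentheses equals $P(j^2)$, where
\[
P(y)=\frac{Q(y)+Q(2)(y-3)-Q(3)(y-2)}{(y-2)(y-3)}.
\]
The numerator vanishes at $2$ and $3$, so $P$ is a polynomial of degree at most $D-2$. Hence
\begin{align}
\label{eq:moments}
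\sum_y\psi(y)Q(y)=0\qquad\text{whenever }\deg Q\le D.
\end{align}

By (\ref{eq:psi}) and the triangle inequality,
\[
\sum_yy\,|\psi(y)|\le\sum_{j\in\Z}\bigg(\frac{j^2}{|j^2-2|\,|j^2-3|}+\frac2{|j^2-2|}+\frac3{|j^2-3|}\bigg).
\]
The summand equals $2$, $4$ and $6$ for $|j|=0$, $1$ and $2$. For $|j|\ge3$ we have $j^2-2\ge7j^2/9$ and $j^2-3\ge2j^2/3$, so the summand is at most $9/j^2$. The total is at most $2+8+12+9<32$.

Let $\psi^+$ and $\psi^-$ be the positive and negative parts of $\psi$. By (\ref{eq:moments}) with $Q(y)=y$, we get $\sum_yy\,\psi^+(y)=\sum_yy\,\psi^-(y)\le16$. So we can define random integers $\xi_0,\xi_1$ by
\[
\Pr[\xi_0=y]=\frac{\psi^+(y)}{16},\qquad\Pr[\xi_1=y]=\frac{\psi^-(y)}{16}\qquad(1\le y\le t),
\]
with the remaining probability at $0$. By (\ref{eq:moments}), their first $D$ moments agree. Their common mean is at most $1$. Using (\ref{eq:moments}) with $Q=1$,
\[
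\Pr[\xi_1>0]-\Pr[\xi_0>0]=-\frac1{16}\sum_{y\ge1}\psi(y)=\frac{\psi(0)}{16}=\frac1{96}.
\]

Let $K^b$ be a uniformly random subset of size $\xi_b$. Each element lies in it with probability $\pi=\E\xi_b/t\le1/t$. A fixed set of $j\le D$ elements is contained in $K^b$ with probability $\E\binom{\xi_b}{j}/\binom tj$. This depends only on the first $D$ moments of $\xi_b$, so it is the same for both values of $b$. By inclusion--exclusion, $K^0$ and $K^1$ are $D$-wise indistinguishable.
\end{proof}

\end{document}
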